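\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{model}{Model (P)}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\mathrm{e}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
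\newcommand{\bA}{\mathbf{A}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\theta}{\vartheta}
\renewcommand{\phi}{\varphi}
\newcommand{\indic}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\grad}{\nabla}
\renewcommand{\L}{\Lambda}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\HS}{\mathrm{HS}}

\title[Debye's law for random divergence-type operators]
{Debye's law, and Wegner estimates down to zero energy for random divergence-type operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider operators $-\div A\grad$ on $\RR^d$ whose coefficients are generated by Poisson distributed grains of random size.
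We prove that the integrated density of states is smooth on an interval $(0,E_0)$, and that its derivative is asymptotic to the density of states of the homogenized operator as the energy tends to zero.
This is Debye's law in pointwise form.
It gives an infinite-volume Wegner estimate with the optimal dependence on the volume, on the length of the energy interval, and on the energy.
The coefficients are merely measurable, contrast and volume fraction are arbitrary, and there is no covering or sign condition.

The proof replaces unique continuation by analytic continuation in the intensity of the Poisson process.
It also shows that the averaged resolvent homogenizes at real energies inside the spectrum.
\end{abstract}

\maketitle

\section{Introduction}

Random divergence-type operators $H_\omega=-\div A_\omega\grad$ describe sound and other classical waves in disordered materials.
A basic principle, going back to Debye \cite{Debye}, says that at low frequencies such a material has the density of states of a homogeneous one.
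In terms of the integrated density of states $N$, this means $N'(E)\sim cE^{d/2-1}$ as $E\downarrow0$.

The integrated statement $N(E)\sim\frac{2c}{d}E^{d/2}$ is a classical result of homogenization theory, see \cite{Kozlov,PF,JKO}, and \cite{LWZ} for recent work in dimension one.
It says nothing about short energy intervals, and it does not even imply that $N$ is continuous.
Long-time homogenization gives finer spectral information \cite{DG}, but its time horizon is finite at each fixed energy.

Arbitrarily short intervals are the subject of Wegner estimates.
For divergence-type operators of alloy type, these were proved under a covering condition in \cite{FK,Stollmann}.
Dicke and Veseli\'c \cite{DV} removed that condition by means of unique continuation for the gradient of eigenfunctions, see also \cite{Dicke}.
Their paper is the starting point of this one.
Their bound is quadratic in the volume, so that it does not yield regularity of $N$, and its constant contains the factor $E^{-2}$.
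Debye's law predicts a bound that is linear in the volume, with a constant of order $E^{d/2-1}$.

The difficulty is that long waves hardly feel the disorder, and Wegner's method deteriorates as the disorder becomes weak.
For Schr\"odinger operators, where volume-linear bounds are available \cite{CHK}, the analogous problem is to bound the density of states uniformly at weak coupling.
We refer to \cite{HKS} for uniform H\"older bounds and to \cite{FH} for a solution on the lattice for a dense set of single-site distributions.
For divergence-type operators there is the further obstacle that the disorder is weak only after homogenization.

Here we prove the pointwise Debye law, together with the asymptotics of all derivatives of $N$, for media made of Poisson distributed grains with a smooth size distribution.
This includes the Boolean model of a two-phase composite, in every dimension and with arbitrary contrast and volume fraction.
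We are not aware of an earlier bound $N'(E)\leq CE^{d/2-1}$ for a non-trivial medium with finite range of dependence in dimension $d\geq2$.

The idea is as follows.
A dilation of the medium changes the energy and the intensity of the Poisson process.
Hence we can make the energy complex at the price of a complex intensity.
An expectation with respect to a complex intensity is a matrix element for a divergence-type operator with \emph{operator-valued} coefficients.
There is much freedom in choosing these coefficients.
Since a dilation does not change the homogenized matrix, we can choose them so that they are almost selfadjoint on all states of low energy.
The complex energy then wins.

Dilations and almost analytic deformations are classical tools \cite{AC,Mourre}.
Duerinckx and Shirley \cite{DS} brought Mourre's theory to the probability space of a stationary Schr\"odinger operator, with results for truncated operators at weak coupling.
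Smoothness and Gevrey regularity of homogenized coefficients in a Poisson intensity were proved in \cite{GGMN,DG2}.

Section~\ref{sec:main} contains the model, Debye's law, and the resolvent estimate on which it rests.
The latter is proved in Section~\ref{sec:proof}.
In Section~\ref{sec:applications} we apply it to homogenization at real energies and to the density of states.
Section~\ref{sec:weak} shows that for dilute or low-contrast media the bounds hold at all energies.

\section{Notation and the main results}\label{sec:main}

Let $d\geq1$, $\L_L=(-L/2,L/2)^d$, and $0<\theta_-\leq\theta_+<\infty$.
All coefficient matrices are real and symmetric and satisfy
\begin{equation}\label{eq:ellip}\tag{Ellip}
\theta_-\Id\leq A\leq\theta_+\Id .
\end{equation}
A function $u\in H^1(U)$ is called \emph{$A$-harmonic} in $U$ if $\div A\grad u=0$ weakly in $U$.
Scalar products are antilinear in the first argument.

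Let $(\mathbb M,\nu)$ be a standard Borel probability space of marks.
A \emph{grain} is a point $(y,s,m)\in\RR^d\times\RR\times\mathbb M$.
It has center $y$ and radius $\e^s$.
For a configuration $\omega$ of grains and $t\in\RR$, the dilated configuration $\e^t\omega$ consists of the grains $(\e^ty,s+t,m)$ with $(y,s,m)\in\omega$.

\begin{model}
Let $\cA$ be a measurable map from finite configurations to matrices satisfying \eqref{eq:ellip}, such that $\cA(\e^t\omega)=\cA(\omega)$ for all $t$.
Let $\phi\in C_c^\infty(\RR)$ be real, and let $\omega$ be the Poisson process with intensity $\phi(s)^2\dd y\dd s\,\nu(\mathrm dm)$.
We set
\[
A_\omega(x):=\cA\bigl(\{(y-x,s,m):(y,s,m)\in\omega,\ |y-x|<\e^s\}\bigr)
\]
and denote by $H_\omega$ the selfadjoint operator in $L^2(\RR^d)$ given by the form $\int\overline{\grad u}\cdot A_\omega\grad v$ on $H^1(\RR^d)$.
\end{model}

Thus $A_\omega(x)$ is determined by the grains covering $x$, and $A_{\e^t\omega}(\e^tx)=A_\omega(x)$.
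In the Boolean model, $A_\omega$ takes one value on the union of the balls $B(y,\e^s)$ and another one outside.
The marks allow for grains of random shape and with arbitrary measurable inner structure.
A further example is $A_\omega(x)=f\bigl(\sum_{(y,s,m)\in\omega}m\,u(\e^{-s}(x-y))\bigr)\Id$, with real marks, measurable $f\colon\RR\to[\theta_-,\theta_+]$, and a measurable $u$ of any sign vanishing outside $B(0,1)$.

The field $A_\omega$ is stationary and has finite range of dependence.
Hence there is a constant matrix $\bar A$ such that, almost surely, $A_\omega(\cdot/h)$ $G$-converges to $\bar A$ on every bounded domain as $h\downarrow0$, see \cite{JKO}.
Consequently
\[
H^h_\omega:=-\div A_\omega(\cdot/h)\grad\ \longrightarrow\ \bar H:=-\div\bar A\grad
\]
in the strong resolvent sense.
The density of states measure is
\[
N(I):=\EE\Tr\bigl[\indic_{\L_1}\chi_I(H_\omega)\indic_{\L_1}\bigr].
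\]
It is finite for bounded $I$ by Nash's heat kernel bound.
We write $N(E):=N([0,E])$.
The same quantity for $\bar H$ is
\[
\bar N(E)=\frac{|B(0,1)|}{(2\pi)^d\sqrt{\det\bar A}}\,E^{d/2}.
\]

\begin{theorem}[Debye's law]\label{thm:debye}
For every model of type \textup{(P)} there is $E_0>0$ such that $N$ is infinitely differentiable on $(0,E_0)$.
For every $j\geq0$ there is a constant $C_j$ such that
\begin{equation}\label{eq:bounds}
|N^{(j)}(E)|\leq C_jE^{d/2-j}\quad\text{for}\quad0<E<E_0,
\end{equation}
and $N^{(j)}(E)=\bar N^{(j)}(E)+o(E^{d/2-j})$ as $E\downarrow0$.
In particular,
\[
\lim_{E\downarrow0}\frac{N'(E)}{E^{d/2-1}}=\frac{d\,|B(0,1)|}{2(2\pi)^d\sqrt{\det\bar A}} .
\]
\end{theorem}

\begin{remark}
By stationarity the theorem contains the two-sided Wegner estimate
\[
\EE\Tr\bigl[\indic_{\L_L}\chi_I(H_\omega)\indic_{\L_L}\bigr]=(1+o(1))\,\bar N(I)\,L^d\qquad(E\downarrow0),
\]
uniformly in $L>0$ and in all Borel sets $I\subset[0,E]$.
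For the Dirichlet restriction of $H_\omega$ to $\L_L$, an upper bound $C\bar N(I)L^d$ cannot hold for all $L$ and $I$.
Indeed, by homogenization its lowest eigenvalue lies with high probability in a deterministic interval of length $o(L^{-2})$, at height of order $L^{-2}$.
\end{remark}

For $\Im z>0$ the operator $\EE(H_\omega-z)^{-1}$ commutes with translations.
It is therefore a Fourier multiplier with a bounded symbol $\hat G(k,z)$.
For $\gamma\in L^1(\RR^d)$ we set
\[
G_\gamma(z):=\int_{\RR^d}\gamma(k)\hat G(k,z)\dd k .
\]
If $\gamma=\overline{\hat f}\,\hat g$ with $f,g\in L^2(\RR^d)$, then $G_\gamma(z)=\EE\langle f,(H_\omega-z)^{-1}g\rangle$.
Theorem~\ref{thm:debye} will follow from a scale-free limiting absorption principle for this function.

\begin{theorem}\label{thm:lap}
For every model of type \textup{(P)} there are $E_0>0$ and constants $C_j$ such that for all $j\geq0$, all Schwartz functions $\gamma$, and all $z$ with $0<|z|<E_0$ and $0<\arg z\leq\pi/2$ we have
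\begin{equation}\label{eq:lap}
\bigl|(z\partial_z)^j\bigl(zG_\gamma(z)\bigr)\bigr|\leq C_j\sum_{l=0}^{j+3}\norm{(k\cdot\grad)^l\gamma}_{L^1}.
\end{equation}
\end{theorem}

The proof uses that a small dilation changes the law of the medium smoothly.
For this reason it does not cover grains of one fixed size, nor the alloy-type model of \cite{DV}.
We make no claim about the spectral type of $H_\omega$, and $E_0$ is not explicit except in Section~\ref{sec:weak}.

\section{Proof of Theorem~\ref{thm:lap}}\label{sec:proof}

After a dilation we may assume that $\supp\phi$ lies in a bounded interval $J=(s_0,0)$.
Then all radii are less than one.
For real $\psi\in L^2(J)$, let $\PP_\psi$ be the Poisson law with $\phi$ replaced by $\psi$.
We call $\psi$ the \emph{amplitude}, and we write $\EE_\psi$ and $G_\gamma(z,\psi)$ accordingly.
If $\omega$ has amplitude $\psi$, then $\e^t\omega$ has amplitude
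\[
\psi_t(s):=\e^{-dt/2}\psi(s-t),\qquad\text{and}\qquad\partial_t\psi_t|_{t=0}=D\psi:=-\psi'-\tfrac d2\psi
\]
for smooth $\psi$.
For $\delta,\eps>0$ consider the open convex set
\[
\cO_{\delta,\eps}:=\{\phi+tD\phi+r:\ t\in\CC,\ r\in L^2(J;\CC),\ |t|<\eps,\ \norm r<\delta\eps\}.
\]
Most of this section is devoted to the following statement.

\begin{proposition}\label{prop:extension}
There are $\delta,\eps_0,E_0>0$ with the following property.
For every $\gamma\in L^1(\RR^d)$ the function $G_\gamma(z,\psi)$ continues holomorphically to the set
\[
0<|z|<2E_0,\quad0<\arg z<\pi,\quad\psi\in\cO_{\delta,\eps},\quad\text{where }\eps:=\min\{\eps_0,\arg z\}.
\]
The continuation is linear in $\gamma$ and satisfies $|zG_\gamma(z,\psi)|\leq4\eps^{-1}\norm\gamma_{L^1}$.
\end{proposition}

It is essential that $|t|$ may exceed $\frac12\arg z$.
Below, $C$ and $c$ denote constants that depend only on $d$ and $\theta_\pm$.

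\subsection{Complex intensities}

A \emph{cell} is a cube $j+[0,1)^d$, $j\in\ZZ^d$.
A grain belongs to the cell that contains its center.
The grains of the cell $j$ influence $A_\omega$ only on $B_j:=j+(-1,2)^d$.

Let $\fh$ be the $L^2$-space of the configurations in one cell, with respect to the reference law $\PP_1$ of amplitude $\indic_J$.
Besides its scalar product, $\fh$ carries the bilinear form $(u,v):=\EE_1[uv]$.
For $\psi\in L^2(J;\CC)$ define
\[
\Omega_\psi(\omega):=\exp\Bigl(\frac12\int_J(1-\psi^2)\Bigr)\prod_{(y,s,m)\in\omega}\psi(s).
\]
The formula $\EE_1\prod_\omega q(s)=\exp\int_J(q-1)$ gives
\[
\norm{\Omega_\psi}=\exp\bigl(\norm{\Im\psi}^2\bigr),\qquad(\Omega_\psi,\Omega_{\tilde\psi})=\exp\Bigl(-\frac12\int_J(\psi-\tilde\psi)^2\Bigr).
\]
The map $\psi\mapsto\Omega_\psi\in\fh$ is entire, and $\Omega_\psi^2=\mathrm d\PP_\psi/\mathrm d\PP_1$ for real $\psi$.

Let $\mathcal R_vu:=u-2(v,u)v/(v,v)$ denote the reflection in $v$.
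For $\norm{\psi-\phi}<1$ put
\[
S_\psi:=\mathcal R_{\Omega_\phi+\Omega_\psi}\mathcal R_{\Omega_\phi}.
\]
This operator preserves the bilinear form, maps $\Omega_\phi$ to $\Omega_\psi$, and equals $\Id$ for $\psi=\phi$.
Since $|(\Omega_\phi+\Omega_\psi,\Omega_\phi+\Omega_\psi)|\geq2$, the operators $S_\psi^{\pm1}$ are holomorphic in $\psi$ and bounded by an absolute constant.
By Cauchy's estimates,
\begin{equation}\label{eq:S}
S_\psi^{\pm1}=\Id\pm\dot S[\psi-\phi]+O(\norm{\psi-\phi}^2),\qquad\norm{\dot S[q]}\leq C\norm q,
\end{equation}
for $\norm{\psi-\phi}\leq1/2$.
Here $\dot S[q]$ is linear in $q$ and antisymmetric for the bilinear form.
If $b$ is a bounded function on $J$, differentiation of $\Omega_{\phi+tb\phi}$ yields
\begin{equation}\label{eq:score}
\dot S[b\phi]\,\Omega_\phi=\Bigl(\sum_{(y,s,m)\in\omega}b(s)-\int_Jb\phi^2\Bigr)\Omega_\phi .
\end{equation}

Now let $\L\subset\L'$ be finite unions of cells, and fix the configuration outside $\L'$.
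Let $\fh_{\L'}$ be the tensor product of the spaces $\fh$ over the cells of $\L'$, and let $\Omega:=\bigotimes\Omega_\phi$.
Let $S_\psi^\L$ act as $S_\psi$ in the cells of $\L$ and as the identity in the others.
For a bounded function $X$ of the configuration in $\L'$ we set
\[
\EE^\L_\psi[X]:=(S^\L_\psi\Omega,\,XS^\L_\psi\Omega).
\]
This is holomorphic in $\psi$.
For real $\psi$ it is the expectation with amplitude $\psi$ in $\L$ and amplitude $\phi$ in $\L'\setminus\L$.
Call a bounded invertible operator $S$ on $\fh_{\L'}$ \emph{admissible} if it preserves the bilinear form and $S\Omega=S^\L_\psi\Omega$.
As $\Omega$ is real, every admissible $S$ satisfies
\begin{equation}\label{eq:similar}
\EE^\L_\psi[X]=\langle\Omega,S^{-1}XS\,\Omega\rangle .
\end{equation}

Let $\bA(x)$ be multiplication by $A_\omega(x)$ on $\CC^d\otimes\fh_{\L'}$, and let $\bH$ be the direct integral of the operators $H_\omega$, acting in $L^2(\RR^d;\fh_{\L'})$.
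The operator $\bA(x)-\theta_-\Id$ has norm at most $\theta_+-\theta_-$ and involves at most $3^d$ cells.
The factors of $S^\L_\psi$ in all other cells commute with it.
Thus, for $\norm{\psi-\phi}\leq1/2$ and with $C_d$ depending only on $d$,
\begin{equation}\label{eq:crude}
\norm{(S^\L_\psi)^{-1}\bA(x)S^\L_\psi-\bA(x)}\leq C_d(\theta_+-\theta_-)\norm{\psi-\phi}.
\end{equation}
This bound is uniform in $\L$, although $\norm{S^\L_\psi}$ may be exponentially large.

\begin{lemma}\label{lem:form}
Let $S$ be bounded and invertible on $\fh_{\L'}$, and set
\[
\fq(\Phi,\Psi):=\int_{\RR^d}\bigl\langle\grad\Phi,(S^{-1}\bA(x)S-\bA(x))\grad\Psi\bigr\rangle\dd x
\]
on $H^1(\RR^d;\fh_{\L'})$.
Let $L\geq1$, $0<\eps\leq(24L)^{-2}$, $E_1>0$, and $\Pi:=\chi_{[0,E_1]}(\bH)$.
Assume that
\[
|\fq(\Phi,\Psi)|\leq L\eps\theta_-\norm{\grad\Phi}\norm{\grad\Psi}
\]
for all $\Phi,\Psi$, and that this holds with $1/8$ in place of $L$ for $\Phi,\Psi\in\Ran\Pi$.
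Then
\[
\norm{S^{-1}(\bH-z)^{-1}S}\leq\frac4{\eps|z|}\qquad\text{for}\quad0<|z|\leq E_1/2,\quad\eps\leq\arg z\leq\pi .
\]
\end{lemma}

\begin{proof}
The vector $\Psi=S^{-1}(\bH-z)^{-1}S\,\Xi$ satisfies
\[
\langle\bH^{1/2}\Phi,\bH^{1/2}\Psi\rangle-z\langle\Phi,\Psi\rangle+\fq(\Phi,\Psi)=\langle\Phi,\Xi\rangle
\]
for all $\Phi\in H^1$.
Choose $\Phi=(\bH-z)|\bH-z|^{-1}\Psi$ and let $a:=\norm{|\bH-z|^{1/2}\Psi}$.
Then $a^2\leq|\fq(\Phi,\Psi)|+\norm\Psi\norm\Xi$.
We have $|\lambda-z|\geq\frac\eps2\max\{\lambda,|z|\}$ for $\lambda\geq0$, and $|\lambda-z|\geq\lambda/2$ for $\lambda\geq E_1$.
Therefore
\[
\theta_-\norm{\grad\Pi\Psi}^2\leq2a^2/\eps,\qquad\theta_-\norm{\grad(\Id-\Pi)\Psi}^2\leq2a^2,
\]
and likewise for $\Phi$.
This gives $|\fq(\Phi,\Psi)|\leq(\frac14+4L\sqrt\eps+2L\eps)a^2\leq a^2/2$.
Hence $\frac\eps2|z|\norm\Psi^2\leq a^2\leq2\norm\Psi\norm\Xi$.
\end{proof}

By \eqref{eq:crude}, the choice $S=S^\L_\psi$ satisfies the first hypothesis of the lemma, but in general not the second.
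We need a better admissible operator.

\subsection{Changing the intensity in a large cube}

Fix $\delta\in(0,1)$.
Since $D\phi=0$ almost everywhere on $\{\phi=0\}$, we can fix a bounded real function $b$ with
\begin{equation}\label{eq:b}
\norm{b\phi-D\phi}\leq\delta .
\end{equation}
Let $R$ be a large even integer, and put
\[
Q:=\L_R,\qquad U:=\L_{6R},\qquad\Sigma:=\L_{6R}\setminus\overline{\L_{3R}},\qquad\tau:=R^{-7d/8}.
\]
Such cubes are unions of cells up to null sets.
Constants $C'$, and the symbols $O$ and $o$ for $R\to\infty$, may depend on the model, on $\delta$ and $b$, and on an exponent $p$.

Take a Poisson process of grains with an extra label $\ell\in[0,2]$ and intensity $\phi(s)^2\dd y\dd s\,\nu(\mathrm dm)\dd\ell$.
Let $\omega_\pm$ consist of the grains with $\ell\leq1\pm\tau b(s)\indic_Q(y)$.
Outside $Q$ the two configurations coincide and have amplitude $\phi$.
In $Q$ they have the amplitudes $\phi\sqrt{1\pm\tau b}$.
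Their densities with respect to $\PP_\phi$ are
\[
\rho_\pm=\exp\Bigl(\mp\tau R^d\int_Jb\phi^2\Bigr)\prod_{y\in Q}(1\pm\tau b(s)).
\]
For $1\leq p\leq R^{d/4}$ and large $R$ we have
\begin{equation}\label{eq:rho}
\EE_\phi\rho_\pm^p=\exp\Bigl(R^d\!\int_J\bigl((1\pm\tau b)^p-1\mp p\tau b\bigr)\phi^2\Bigr)\leq\exp(C'p^2\tau^2R^d)\leq2 .
\end{equation}

Let $T_\omega$ be the inverse of $-\div A_\omega\grad$ on $U$ with Dirichlet boundary conditions.
We abbreviate $A_\pm:=A_{\omega_\pm}$ and $T_\pm:=T_{\omega_\pm}$.
A fraction of order $\tau$ of the grains has been changed, so the natural size of $T_+-T_-$ in $L^2(U)$ is $\tau R^2$.
The next lemma gains a factor $\delta$.

\begin{lemma}\label{lem:coupling}
There is $C_*=C_*(d,\theta_\pm)$ such that, for every $n\in\NN$,
\[
\PP\bigl(\norm{\indic_\Sigma(T_+-T_-)\indic_\Sigma}>C_*\delta\tau R^2\bigr)=O(R^{-n}).
\]
\end{lemma}

The proof uses the large-scale Lipschitz estimate of stochastic homogenization, which originates in \cite{AS}.
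We recall the version we need.
It is elementary for $d=1$.

\begin{theorem}[{see \cite[Theorem~3.3]{AKM}}]\label{thm:AKM}
Let $A$ be a stationary field with finite range of dependence that satisfies \eqref{eq:ellip}.
There are a constant $C_{\mathrm{Lip}}$ and a random variable $\cX\geq1$ with finite moments of all orders such that, whenever $\cX\leq r\leq r'$ and $v$ is $A$-harmonic in $B(0,r')$,
\[
r^{-d-2}\inf_{a\in\RR}\norm{v-a}_{L^2(B(0,r))}^2\leq C_{\mathrm{Lip}}\,(r')^{-d-2}\norm v^2_{L^2(B(0,r'))}.
\]
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:coupling}]
Let $\cF_0$ be generated by the grains outside $Q$.
We estimate first the conditional mean of $T_+-T_-$ and then its fluctuation.

\emph{Step 1: The mean.}
Fix the configuration $\omega^{\mathrm{ex}}$ outside $Q$, take $\L=\L'=Q$, and let $\cT(\psi):=R^{-2}\EE^Q_\psi[T_\omega]$.
By \eqref{eq:similar}, $R^2\cT(\psi)$ is a compression of the Dirichlet solution operator for the coefficient $(S^Q_\psi)^{-1}\bA S^Q_\psi$.
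By \eqref{eq:crude}, this coefficient has real part at least $\theta_-/2$ if $\norm{\psi-\phi}<c$.
So $\cT$ is holomorphic on this ball, and $\norm{\cT(\psi)}\leq C$ by Poincar\'e's inequality.
Its first and second derivatives are bounded by $C$ on the ball of half the radius.

We claim that for every fixed small real $t$,
\begin{equation}\label{eq:claim}
\sup_{\omega^{\mathrm{ex}}}\norm{\cT(\phi_t)-\cT(\phi)}\to0\qquad(R\to\infty).
\end{equation}
We use that $G$-convergence is sequentially compact and local, see \cite{JKO}.
Let $R_n\to\infty$ and let $\omega^{\mathrm{ex}}_n$ be arbitrary.
Along a subsequence, $A_{\omega_n^{\mathrm{ex}}}(R_n\cdot)$ has a $G$-limit $A^\infty$ on $\L_6$.
Let $\omega$ have law $\PP_\phi$, so that $\e^t\omega$ has law $\PP_{\phi_t}$.
Almost surely, both $A_\omega(R_n\cdot)$ and $A_{\e^t\omega}(R_n\cdot)=A_\omega(\e^{-t}R_n\cdot)$ $G$-converge to $\bar A$.

In both configurations replace the grains outside $\L_{R_n}$ by $\omega^{\mathrm{ex}}_n$.
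By locality, the two resulting rescaled fields have the same $G$-limit, namely $\bar A$ in $\L_1$ and $A^\infty$ outside.
By Rellich's theorem their Dirichlet inverses converge in the operator norm of $L^2(\L_6)$, to the same limit.
These inverses are the rescaled operators $R_n^{-2}T$.
Bounded convergence proves \eqref{eq:claim}.

Since $\norm{\phi_t-\phi-tD\phi}\leq C't^2$, we obtain $\norm{\cT'(\phi)[D\phi]}\leq C'|t|+o(1)$ for each small $t\neq0$.
Hence $\cT'(\phi)[D\phi]\to0$, and \eqref{eq:b} gives $\norm{\cT'(\phi)[b\phi]}\leq C\delta+o(1)$, uniformly in $\omega^{\mathrm{ex}}$.
Finally, $\phi\sqrt{1\pm\tau b}=\phi\pm\frac\tau2b\phi+O(\tau^2)$.
For large $R$ it follows that
\begin{equation}\label{eq:mean}
\norm{\EE[T_+-T_-\mid\cF_0]}\leq C\delta\tau R^2 .
\end{equation}

\emph{Step 2: Green functions.}
Let $X(\omega)$ be the smallest constant such that
\[
\norm{\grad v}^2_{L^2(B_j)}\leq X(\omega)R^{-d-2}\norm v_{L^2(\L_{2R})}^2
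\]
for all cells $j$ of $Q$ and all $v$ that are $A_\omega$-harmonic in $\L_{2R}$.
Theorem~\ref{thm:AKM}, applied with center $j$ and $r'=R/4$, and Caccioppoli's inequality give $X\leq C'\max_j\cX_j^d$.
(If $\cX_j$ is of order $R$ or larger, Caccioppoli's inequality alone suffices.)
Thus $\EE_\phi X^p\leq C'R^d$ for every $p$.
By \eqref{eq:rho} and the Cauchy--Schwarz inequality, $\EE X(\omega_\pm)^p\leq C'R^d$ as well.

Let $g_\omega$ be the kernel of $T_\omega$.
For $x\in\Sigma$ the function $g_\omega(x,\cdot)$ is $A_\omega$-harmonic in $\L_{2R}$.
It is bounded there by $CR^{2-d}$, because $\norm{T_\omega}\leq CR^2$ and the De Giorgi--Moser bound applies in each variable.
Therefore
\begin{equation}\label{eq:green}
\norm{\grad g_\omega(x,\cdot)}^2_{L^2(B_j)}\leq CX(\omega)R^{2-2d}.
\end{equation}
Suppose that two coefficients $A_1,A_2$ agree outside a set $V\subset\L_{R+2}$.
For distinct $x,x'\in\Sigma$, the resolvent identity and the energy estimate give
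\begin{gather}
g_1(x,x')-g_2(x,x')=\int_V\grad g_1(x,\cdot)\cdot(A_2-A_1)\grad g_2(x',\cdot),\label{eq:resolvent}\\
\norm{\grad(g_1-g_2)(x,\cdot)}_{L^2(U)}\leq C\norm{\grad g_2(x,\cdot)}_{L^2(V)}.\label{eq:energy}
\end{gather}

\emph{Step 3: The fluctuation.}
Fix distinct $x,x'\in\Sigma$, and put
\[
u_\pm:=g_{\omega_\pm}(x,\cdot),\qquad v_\pm:=g_{\omega_\pm}(x',\cdot),\qquad Y:=g_{\omega_+}(x,x')-g_{\omega_-}(x,x').
\]
Write $|w|_j:=\norm{\grad w}_{L^2(B_j)}$, and let $M$ be the maximum of $|u_\pm|_j$ and $|v_\pm|_j$ over both signs and all cells of $Q$.
Let $Z$ be the set of cells in which $\omega_+\neq\omega_-$.
Let $\iota_j=1$ if $B_j$ meets $\bigcup_{i\in Z}B_i$, and $\iota_j=0$ otherwise.
Define
\[
a_j:=M\bigl(|u_+-u_-|_j+|v_+-v_-|_j+M\iota_j\bigr).
\]
By \eqref{eq:energy} with $V=\bigcup_{i\in Z}B_i$, we have $\sum_ja_j^2\leq CM^4\,\#Z$.

Replace the labeled grains in one cell $j$ of $Q$ by an independent copy, and mark the new quantities with a tilde.
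By \eqref{eq:resolvent},
\[
Y-\tilde Y=\int_{B_j}\grad u_+\cdot(\tilde A_+-A_+)\grad\tilde v_+-\int_{B_j}\grad u_-\cdot(\tilde A_--A_-)\grad\tilde v_- .
\]
By \eqref{eq:energy} with $V=B_j$, the numbers $|u_\pm|_j$ and $|\tilde v_\pm|_j$ are at most $C\min\{M,\tilde M\}$.
So $|Y-\tilde Y|\leq C\min\{M,\tilde M\}^2$ in all cases.
If $\iota_j=\tilde\iota_j=0$, then $\tilde A_+-A_+=\tilde A_--A_-$ on $B_j$, and therefore
\[
|Y-\tilde Y|\leq CM|u_+-u_-|_j+C\tilde M|\tilde v_+-\tilde v_-|_j .
\]
Altogether, $|Y-\tilde Y|\leq C(a_j+\tilde a_j)$.

Number the cells of $Q$, and let $\cF_j$ be generated by $\cF_0$ and the first $j$ cells.
The $j$-th martingale difference of $Y$ is $\EE[Y-\tilde Y\mid\cF_j]$.
Its modulus is at most $C\EE[a_j\mid\cF_j]+C\EE[a_j\mid\cF_{j-1}]$.
We apply Burkholder's square function inequality and then Stein's inequality
\[
\Bigl\|\Bigl(\sum_j\EE[a_j\mid\cF_j]^2\Bigr)^{1/2}\Bigr\|_{L^p}\leq C_p\Bigl\|\Bigl(\sum_ja_j^2\Bigr)^{1/2}\Bigr\|_{L^p},
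\]
which holds for every filtration and $1<p<\infty$, see \cite[Chapter~IV]{Stein}.
The number $\#Z$ is bounded by a Poisson variable with mean $C'\tau R^d=C'R^{d/8}$.
With \eqref{eq:green} we get, for $p\geq16$,
\[
\norm{Y-\EE[Y\mid\cF_0]}_{L^p}\leq C'\norm{M^2(\#Z)^{1/2}}_{L^p}\leq C'R^{2-2d}R^{d/32}R^{d/16}.
\]
Minkowski's inequality in $(x,x')\in\Sigma\times\Sigma$ now shows that the Hilbert--Schmidt norm of
\[
\indic_\Sigma\bigl(T_+-T_--\EE[T_+-T_-\mid\cF_0]\bigr)\indic_\Sigma
\]
has $L^p$-norm at most $C'R^{2-d+3d/32}=C'\tau R^2R^{-d/32}$.
As $p$ is arbitrary, Markov's inequality and \eqref{eq:mean} prove the lemma.
\end{proof}

The following deterministic lemma converts this into a bound for solutions.

\begin{lemma}\label{lem:solutions}
Let $A_1=A_2$ outside $\L_{R+2}$, let $T_i$ be the Dirichlet inverse for $A_i$ on $U$, and let $u_i$ be $A_i$-harmonic in $U$.
Then
\[
\Bigl|\int_U\grad u_1\cdot(A_1-A_2)\grad u_2\Bigr|\leq CR^{-2}\norm{\indic_\Sigma(T_1-T_2)\indic_\Sigma}\,\norm{\grad u_1}_{L^2(U)}\norm{\grad u_2}_{L^2(U)}.
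\]
\end{lemma}

\begin{proof}
We may assume that the $u_i$ are real and have mean zero.
Choose $\kappa\in C_c^\infty(\L_{5R})$ with $\kappa=1$ on $\L_{4R}$ and $|\grad\kappa|\leq C/R$.
Then $\kappa u_i=T_if_i$, where $f_i\in H^{-1}(U)$ is the functional
\[
f_i(w)=\int\grad w\cdot A_i\grad(\kappa u_i)=\int\bigl(u_i\grad w-w\grad u_i\bigr)\cdot A_i\grad\kappa .
\]
If $w$ is $A_1$-harmonic in $\Sigma$, the inequalities of Poincar\'e and Caccioppoli give
\begin{equation}\label{eq:functional}
|f_i(w)|\leq CR^{-1}\norm{\grad u_i}\norm w_{L^2(\Sigma)}.
\end{equation}
This applies to $w=(T_1-T_2)f$ for every $f\in H^{-1}(U)$.
By the symmetry of $T_i$,
\[
\int\grad u_1\cdot(A_2-A_1)\grad u_2=f_2(\kappa u_1)-f_1(\kappa u_2)=f_1\bigl((T_1-T_2)f_2\bigr).
\]
Moreover, $\int f\,(T_1-T_2)f_2=f_2((T_1-T_2)f)$ for $f\in L^2(\Sigma)$.
So \eqref{eq:functional} yields
\[
\norm{(T_1-T_2)f_2}_{L^2(\Sigma)}\leq CR^{-1}\norm{\grad u_2}\norm{\indic_\Sigma(T_1-T_2)\indic_\Sigma}.
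\]
A second application of \eqref{eq:functional} finishes the proof.
\end{proof}

\subsection{An operator with a small commutator}

Let $\mathcal K$ be the $L^2$-space of the configurations in $\L_{7R}$ with respect to $\PP_\phi$, and let
\[
\sigma:=\sum_{y\in Q}b(s)-R^d\int_Jb\phi^2\in\mathcal K .
\]

\begin{lemma}\label{lem:W}
For all sufficiently large $R$ there is a bounded, real, antisymmetric operator $W$ on $\mathcal K$ with $W1=\sigma$ and the following property.
Fix any configuration outside $\L_{7R}$, and let $\Phi,\Psi\in H^1(\L_{8R};\mathcal K)$ be such that $\Phi_\omega$ and $\Psi_\omega$ are almost surely $A_\omega$-harmonic in $\L_{8R}$.
Then
\begin{equation}\label{eq:W}
\Bigl|\int_{\L_{8R}}\bigl\langle\grad\Phi,[\bA(x),W]\grad\Psi\bigr\rangle\dd x\Bigr|\leq C\delta\norm{\grad\Phi}\norm{\grad\Psi}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cG$ be the event that
\[
\rho_+(\omega_+)\leq2,\qquad\rho_-(\omega_-)\leq2,\qquad\norm{\indic_\Sigma(T_+-T_-)\indic_\Sigma}\leq C_*\delta\tau R^2 .
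\]
It depends only on the grains in $\L_{7R}$.
By \eqref{eq:rho} with $p=R^{d/4}$, we have $\PP(\rho_\pm(\omega_\pm)>2)\leq2^{2-p}$.
Together with Lemma~\ref{lem:coupling}, this shows that $\PP(\cG^c)=O(R^{-n})$ for every $n$.

Define a real operator $K$ on $\mathcal K$ by
\[
\langle u,Kv\rangle:=\EE\bigl[\indic_\cG\,\overline{u(\omega_+)}\,v(\omega_-)\bigr].
\]
Since $\EE[\indic_\cG|u(\omega_\pm)|^2]\leq2\norm u^2$, we have $\norm K\leq2$.
Furthermore,
\[
\int\bigl\langle\grad\Phi,[\bA,K]\grad\Psi\bigr\rangle=\EE\Bigl[\indic_\cG\int_U\overline{\grad\Phi_{\omega_+}}\cdot(A_+-A_-)\grad\Psi_{\omega_-}\Bigr].
\]
By Lemma~\ref{lem:solutions} and the Cauchy--Schwarz inequality, this is bounded in modulus by $C\delta\tau\norm{\grad\Phi}\norm{\grad\Psi}$.
The same holds for $K^*$.
Hence $W_0:=(K-K^*)/(2\tau)$ satisfies \eqref{eq:W}.

It remains to adjust $W_01$.
We have $0\leq K1\leq\rho_+$, so that
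\[
\norm{\rho_+-K1}^2\leq\langle\rho_+,\rho_+-K1\rangle=\EE[\indic_{\cG^c}\rho_+(\omega_+)]\leq\PP(\cG^c)^{1/2}(\EE_\phi\rho_+^3)^{1/2}.
\]
Thus $\norm{\rho_+-K1}=o(\tau)$, and in the same way $\norm{\rho_--K^*1}=o(\tau)$.
With $\beta:=R^d\int_Jb^2\phi^2$, the exponential formula for Poisson processes gives
\[
\norm{\rho_\pm}^2=\e^{\tau^2\beta},\qquad\langle\rho_+,\rho_-\rangle=\e^{-\tau^2\beta},\qquad\langle\rho_\pm,\sigma\rangle=\pm\tau\beta,\qquad\norm\sigma^2=\beta .
\]
Consequently
\[
\Bigl\|\frac{\rho_+-\rho_-}{2\tau}-\sigma\Bigr\|^2=\frac{\sinh(\tau^2\beta)}{\tau^2}-\beta=O(\tau^4R^{3d})=O(R^{-d/2}).
\]
So $w:=\sigma-W_01$ tends to zero in norm.
It is real and orthogonal to $1$.
Therefore $W:=W_0+\langle1,\cdot\rangle w-\langle w,\cdot\rangle1$ has all the required properties once $\norm w\leq\delta$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop:extension}]
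Let $\delta$ be small, depending only on $d$ and $\theta_\pm$.
Choose $b$ as in \eqref{eq:b}, and fix $R$ as in Lemma~\ref{lem:W}.
Constants $C_R$ may depend on these choices and on the model.
Tile $\RR^d$ by the translates $Q$ of $\L_R$ by $R\ZZ^d$, and let $nQ$ be the concentric cube of side $nR$.
Let $\L$ be a finite union of tiles and $\L':=\bigcup_{Q\subset\L}7Q$.
Fix the configuration outside $\L'$.
No constant will depend on it or on $\L$.

\emph{Step 1: The admissible operator.}
Multiplication by $\bigotimes\Omega_\phi$ maps $\mathcal K$ isometrically onto the subspace of $\fh_{7Q}$ of functions vanishing where $\bigotimes\Omega_\phi$ does.
This subspace reduces all multiplication operators.
We transfer $W$ to it, extend by zero, and call the result $W_Q$.
Put
\[
V_Q:=W_Q-\sum_{j\subset Q}\dot S_j[b\phi],
\]
where $\dot S_j$ acts in the cell $j$.
This operator is antisymmetric for the bilinear form.
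By \eqref{eq:score} and $W1=\sigma$, it satisfies $V_Q\Omega=0$.
Hence, for $\psi=\phi+tD\phi+r\in\cO_{\delta,\eps}$ and small $\eps$, the operator
\[
S:=S^\L_\psi\prod_{Q\subset\L}\e^{tV_Q}
\]
is admissible, whatever the order of the product.
We order the tiles by their $7^d$ classes modulo $7R\ZZ^d$.
Factors of the same class act on disjoint sets of cells.

Conjugate $\bA(x)$ first by $S^\L_\psi$ and then by one class after the other.
At each stage only those factors matter that act on a cell already involved.
Thus the number of factors that matter is bounded in terms of $d$.
Expanding them to first order, and using \eqref{eq:S}, we obtain
\[
S^{-1}\bA(x)S-\bA(x)=t\sum_{Q\subset\L}[\bA(x),W_Q]+\sum_{j\subset\L}\bigl[\bA(x),\dot S_j[r+t(D\phi-b\phi)]\bigr]
\]
up to an error of norm at most $C_R\eps^2$.
By \eqref{eq:b}, the second sum has norm at most $C\delta\eps$.
In the first sum, $[\bA(x),W_Q]$ vanishes for $x\notin8Q$ and has norm at most $C_R$.
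So the first hypothesis of Lemma~\ref{lem:form} holds with $L=C_R$.

\emph{Step 2: States of low energy.}
Let $E_1\leq1$ and $\Phi,\Psi\in\Ran\chi_{[0,E_1]}(\bH)$.
On $8Q$ write $\Psi=\Psi_Q+\Psi_Q^0$.
Here, for each configuration, $\Psi_Q$ is $A_\omega$-harmonic, and $\Psi^0_Q\in H^1_0(8Q)$ solves $-\div A_\omega\grad\Psi_Q^0=H_\omega\Psi$.
The cubes $8Q$ have bounded overlap, so
\[
\sum_Q\norm{\grad\Psi_Q}^2\leq C\norm{\grad\Psi}^2,\qquad\sum_Q\norm{\grad\Psi^0_Q}^2\leq CR^2\norm{\bH\Psi}^2\leq CR^2E_1\norm{\grad\Psi}^2.
\]
Decompose $\Phi$ in the same way.
To the pair $\Phi_Q,\Psi_Q$ apply \eqref{eq:W}, for fixed grains outside $7Q$.
For the other terms use $\norm{[\bA(x),W_Q]}\leq C_R$.
The Cauchy--Schwarz inequality then gives
\[
|\fq(\Phi,\Psi)|\leq\eps\bigl(C\delta+C_R\sqrt{E_1}+C_R\eps\bigr)\norm{\grad\Phi}\norm{\grad\Psi}.
\]
The constant $C$ depends only on $d$ and $\theta_\pm$, so we may assume that $\delta$ was chosen with $C\delta\leq\theta_-/16$.
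Now choose $E_1$ and $\eps_0$ so small that Lemma~\ref{lem:form} applies for all $\eps\leq\eps_0$, and put $E_0:=E_1/4$.

\emph{Step 3: Infinite volume.}
Write $\gamma=\overline{\hat f}\,\hat g$ with $\norm f\norm g=\norm\gamma_{L^1}$.
Let $G^\L(z,\psi)$ be the $\PP_\phi$-average, over the grains outside $\L'$, of
\[
\EE^\L_\psi\bigl[\langle f,(H_\omega-z)^{-1}g\rangle\bigr]=\bigl\langle f\otimes\Omega,\,S^{-1}(\bH-z)^{-1}S\,(g\otimes\Omega)\bigr\rangle .
\]
The left side is holomorphic in $(z,\psi)$, and the equality is \eqref{eq:similar}.
By Lemma~\ref{lem:form}, $|zG^\L(z,\psi)|\leq4\eps^{-1}\norm\gamma_{L^1}$ on the set in the proposition.

Let $\L\uparrow\RR^d$ along a sequence.
For real $\psi$, the medium defining $G^\L$ can be coupled to one with law $\PP_\psi$ so that the two eventually agree on every bounded set.
This implies strong resolvent convergence, and hence $G^\L(z,\psi)\to G_\gamma(z,\psi)$.

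A complex $\psi\in\cO_{\delta,\eps}$ lies in the complex span of the real functions $\phi$, $\Re\psi$, $\Im\psi$.
The intersection of this span with $\cO_{\delta,\eps}$ is convex, and its real points form a set of uniqueness.
By Vitali's theorem $G^\L(z,\psi)$ converges.
The limit is holomorphic and obeys the same bound.
As it is determined by its values at real $\psi$, it depends only on $\gamma$, and it does so linearly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lap}]
Put $F(\zeta,\psi,\gamma):=\e^\zeta G_\gamma(\e^\zeta,\psi)$.
With $U_tf:=\e^{-dt/2}f(\e^{-t}\cdot)$ we have $H_{\e^t\omega}=\e^{-2t}U_tH_\omega U_t^{-1}$.
For real $\psi\in C_c^\infty(J)$ and small real $t$, this means
\[
F(\zeta-2t,\psi_t,\gamma_t)=F(\zeta,\psi,\gamma),\qquad\gamma_t(k):=\e^{dt}\gamma(\e^tk).
\]
Differentiate at $t=0$, and write $\tilde D:=d+k\cdot\grad$.
In the domain of Proposition~\ref{prop:extension} we get
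\begin{equation}\label{eq:transport}
-2\partial_\zeta F(\zeta,\psi,\gamma)+\partial_\psi F(\zeta,\psi,\gamma)[D\psi]+F(\zeta,\psi,\tilde D\gamma)=0 .
\end{equation}
By the identity theorem on finite-dimensional subspaces, \eqref{eq:transport} also holds for the complex $\psi\in C_c^\infty(J)$ in that domain.

Fix $j$, let $n:=j+2$, and define for $\eta\geq0$
\[
\psi(\eta):=\sum_{l=0}^n\frac{(-i\eta)^l}{l!}D^l\phi,\qquad\gamma(\eta):=\sum_{l=0}^n\frac{(-i\eta)^l}{l!}\tilde D^l\gamma .
\]
For $\Re\zeta<\log E_0$ and $0<\Im\zeta\leq\pi/2$, set $F_\eta(\zeta):=F(\zeta+2i\eta,\psi(\eta),\gamma(\eta))$.
We have $\psi(\eta)=\phi-i\eta D\phi+O(\eta^2)$.
Hence there is $\eta_0\in(0,1)$ with $3\eta_0/2\leq\eps_0$ such that, for $0<\eta\leq\eta_0$, the ball of radius $\delta\eta/2$ about $\psi(\eta)$ lies in $\cO_{\delta,3\eta/2}$.
The disc of radius $\eta/2$ about $\zeta+2i\eta$ lies in $\{3\eta/2<\Im\zeta<\pi,\ \Re\zeta<\log2E_0\}$.
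On the product of this disc and this ball, $F$ is holomorphic and is bounded by $3/\eta$ times the $L^1$-norm of its third argument.

By \eqref{eq:transport}, everything except the last Taylor terms cancels in $\partial_\eta F_\eta$:
\begin{multline*}
\partial_\eta F_\eta(\zeta)=\frac{i(-i\eta)^n}{n!}\Bigl(\partial_\psi F\bigl(\zeta+2i\eta,\psi(\eta),\gamma(\eta)\bigr)[D^{n+1}\phi]\\
+F\bigl(\zeta+2i\eta,\psi(\eta),\tilde D^{n+1}\gamma\bigr)\Bigr).
\end{multline*}
Let $[\gamma]$ denote the sum on the right side of \eqref{eq:lap}.
Cauchy's estimates give
\[
|\partial_\zeta^j\partial_\eta F_\eta(\zeta)|\leq C_j\eta^{n-j-2}[\gamma]=C_j[\gamma],\qquad|\partial_\zeta^jF_{\eta_0}(\zeta)|\leq C_j[\gamma].
\]
Since $\Im\zeta>0$, the function $\partial^j_\zeta F_\eta(\zeta)$ is continuous at $\eta=0$.
Integration over $\eta\in(0,\eta_0)$ bounds $\partial_\zeta^jF_0(\zeta)$, and this is \eqref{eq:lap}.
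\end{proof}

\section{Applications}\label{sec:applications}

Let $G^h_\gamma$ and $N^h$ be defined like $G_\gamma$ and $N$, but for the operator $H^h_\omega$.
By scaling,
\[
zG^h_\gamma(z)=h^2z\,G_{h^{-d}\gamma(\cdot/h)}(h^2z),\qquad N^h(I)=h^{-d}N(h^2I).
\]
The right side of \eqref{eq:lap} does not change when $\gamma$ is replaced by $h^{-d}\gamma(\cdot/h)$.
Therefore $G^h_\gamma$ satisfies \eqref{eq:lap}, with the same constants, for $|z|<E_0/h^2$.

\subsection{Homogenization without absorption}

Resolvent convergence concerns spectral parameters off the spectrum, that is, absorbing media.
For the averaged field we can now set the absorption to zero before homogenizing.

\begin{corollary}\label{cor:hom}
Let $f,g$ be Schwartz functions and let $I\subset(0,\infty)$ be a compact interval with $h^2\max I<E_0$.
Then the boundary value
\[
\lim_{\eta\downarrow0}\EE\langle f,(H^h_\omega-E-i\eta)^{-1}g\rangle
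\]
exists and is a smooth function of $E\in I$.
As $h\downarrow0$, it converges in $C^\infty(I)$ to $\langle f,(\bar H-E-i0)^{-1}g\rangle$.
The same statements hold for $G_\gamma^h(E+i0)$ and every Schwartz function $\gamma$.
\end{corollary}

\begin{proof}
On $\{|z|\in I,\ 0<\arg z\leq\pi/2\}$ each derivative of $G^h_\gamma$ is bounded, uniformly in $h$.
So $G^h_\gamma$ extends smoothly to the closure, and the extensions are precompact in every $C^j$-norm.
For $\Im z>0$, strong resolvent convergence gives $G^h_\gamma(z)\to\int\gamma(k)(k\cdot\bar Ak-z)^{-1}\dd k$.
This identifies every limit point.
\end{proof}

\subsection{The density of states}

Theorem~\ref{thm:lap} concerns integrable weights in momentum space, whereas $N$ corresponds to $\gamma=1$.
The next lemma controls large momenta.
For a bounded Borel set $I$, let $a_I\geq0$ be the symbol of the Fourier multiplier $\EE\chi_I(H_\omega^h)$.

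\begin{lemma}\label{lem:momenta}
We have
\[
\int a_I(k)\frac{\mathrm dk}{(2\pi)^d}=N^h(I),\qquad\theta_-\int|k|^2a_I(k)\frac{\mathrm dk}{(2\pi)^d}\leq\int_IE\dd N^h(E).
\]
\end{lemma}

\begin{proof}
If $a\geq0$, then $\Tr[\indic_{\L_1}a(-i\grad)\indic_{\L_1}]=(2\pi)^{-d}\int a$.
This gives the first identity.
With $P:=\chi_I(H^h_\omega)$, it also gives
\[
\theta_-\int|k|^2a_I(k)\frac{\mathrm dk}{(2\pi)^d}=\theta_-\EE\norm{\indic_{\L_1}\grad P}_\HS^2\leq\EE\norm{\indic_{\L_1}Y}_\HS^2,
\]
where $Y:=A_\omega(\cdot/h)^{1/2}\grad P$.
By stationarity, $\EE\norm{\indic_{\L_1}Y\indic_{\L_1+j}}^2_\HS=\EE\norm{\indic_{\L_1-j}Y\indic_{\L_1}}^2_\HS$.
Summing over $j\in\ZZ^d$, we find
\[
\EE\norm{\indic_{\L_1}Y}_\HS^2=\EE\norm{Y\indic_{\L_1}}_\HS^2=\EE\Tr[\indic_{\L_1}H^h_\omega P\indic_{\L_1}]=\int_IE\dd N^h(E).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:debye}]
Let $h^2<E_0$ and $I_0:=(1/2,1)$.
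The constants in this proof may depend on the model but not on $h$.
Choose a partition of unity $1=\sum_{l\geq0}\gamma_l$ with $0\leq\gamma_l\in C_c^\infty(\RR^d)$, such that $\gamma_l=\gamma_1(2^{1-l}\cdot)$ is supported in $\{|k|\geq2^{l-1}\}$ for $l\geq1$.

The measure $I\mapsto(2\pi)^{-d}\int\gamma_la_I$ has the Stieltjes transform $(2\pi)^{-d}G^h_{\gamma_l}$.
So on $I_0$ it has the smooth density $n_l^h(E):=\pi^{-1}(2\pi)^{-d}\Im G^h_{\gamma_l}(E+i0)\geq0$.
By \eqref{eq:lap},
\begin{equation}\label{eq:high}
\norm{n_l^h}_{C^j(I_0)}\leq C_j2^{ld}\qquad\text{for all }j.
\end{equation}
By Lemma~\ref{lem:momenta}, $N^h$ has the density $n^h=\sum_ln_l^h$ on $I_0$, and almost everywhere
\begin{equation}\label{eq:tail}
\theta_-\sum_{l\geq1}4^{l-1}n^h_l\leq n^h<\infty .
\end{equation}
Choose $l_0\geq0$ with $\theta_-4^{l_0}\geq2$.
By \eqref{eq:tail} the terms with $l>l_0$ contribute at most half of $n^h$.
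Hence $n^h\leq2\sum_{l\leq l_0}n^h_l\leq C$.
Inserting this into \eqref{eq:tail} gives $\norm{n_l^h}_{C^0(I_0)}\leq C4^{-l}$.

We interpolate between this bound and \eqref{eq:high}.
For $i\geq1$ and $j=(d+2)i$,
\[
\norm{n^h_l}_{C^i}\leq C_i\norm{n_l^h}_{C^0}^{1-i/j}\norm{n_l^h}_{C^j}^{i/j}\leq C_i2^{-2l+(d+2)li/j}=C_i2^{-l}.
\]
So $\sum_ln^h_l$ converges in every $C^i(I_0)$, uniformly in $h$.
Thus $n^h$ is smooth, with bounds independent of $h$.
By Corollary~\ref{cor:hom}, each $n^h_l$ converges in $C^\infty$ to the corresponding density for $\bar H$.
Therefore $n^h\to\bar N'$ in every $C^i(I_0)$ as $h\downarrow0$.

The intervals $h^2I_0$ with $h^2<E_0$ cover $(0,E_0)$, and $N'(h^2E)=h^{d-2}n^h(E)$ for $E\in I_0$.
This proves the theorem for $j\geq1$.
The case $j=0$ follows by integration, because $H_\omega$ has trivial kernel and so $N(\{0\})=0$.
\end{proof}

\section{Stronger results for weak disorder}\label{sec:weak}

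The restriction to small energies entered only through the operators $W_Q$.
They are not needed when \eqref{eq:crude} is already good enough.

\begin{theorem}\label{thm:weak}
There is $c_d>0$, depending only on $d$, with the following property.
Consider a model of type \textup{(P)} with $\supp\phi\subset(-\infty,0)$ and
\begin{equation}\label{eq:weak}
\frac{\theta_+-\theta_-}{\theta_-}\,\bigl\|\phi'+\tfrac d2\phi\bigr\|_{L^2}\leq c_d .
\end{equation}
Then Theorems~\ref{thm:debye} and~\ref{thm:lap} hold with $E_0=\infty$.
In particular, $N$ is smooth on $(0,\infty)$, and $N'(E)\leq C_1E^{d/2-1}$ for all $E>0$.
\end{theorem}

\begin{proof}
Let $c_d:=1/(16C_d)$ with $C_d$ from \eqref{eq:crude}, and let $\delta:=c_d\theta_-/\theta_+$.
Choose $\eps_0\leq24^{-2}$ with $(\norm{D\phi}+\delta)\eps_0\leq1/2$.
For $\eps\leq\eps_0$ and $\psi\in\cO_{\delta,\eps}$, the right side of \eqref{eq:crude} is at most $\eps\theta_-/8$.
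So Lemma~\ref{lem:form} applies to $S=S^\L_\psi$ with $L=1$ and arbitrary $E_1$.
Step~3 of the proof of Proposition~\ref{prop:extension} now gives that proposition with $E_0=\infty$.
The remaining arguments are unchanged, since their constants do not depend on $E_0$.
\end{proof}

\begin{remark}
Condition \eqref{eq:weak} holds at any contrast if the grains are dilute enough, and at any density if the contrast is small enough.
Unique continuation may fail in these media.
For $d\geq3$, a grain may carry Filonov's coefficient \cite{Filonov}, which has a compactly supported eigenfunction.
Every isolated grain then contributes an eigenvalue proportional to $\e^{-2s}$.
If all grains had the same size, $N$ would jump, however dilute they were.
So some regularity of the size distribution is necessary in Theorem~\ref{thm:weak}.
\end{remark}

\end{document}
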